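\documentclass[11pt, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remo}{Remark}
\numberwithin{equation}{section}

\newcommand{\Bn}{\mathbb{N}}
\newcommand{\Bz}{\mathbb{Z}}
\newcommand{\Br}{\mathbb{R}}
\newcommand{\Bc}{\mathbb{C}}
\newcommand{\Bd}{\overline{\mathbb{D}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Entropy and integrability on $T^2$]
{Geodesic flows on $T^2$ with vanishing topological entropy need not be integrable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37C40, Secondary 53C22, 37J35, 32Q65}
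\keywords{topological entropy, geodesic flows on tori, integrability, holomorphic discs}

\begin{abstract}
Glasmachers and Knieper showed that a Riemannian geodesic flow on $T^2$ with zero topological entropy resembles an integrable one at large scale. They asked whether such a flow is integrable, and whether the large-scale structure in turn forces zero entropy. We answer both questions in the negative, by smooth metrics arbitrarily close to the Euclidean one. The first metric has zero entropy and an open ergodic component. The second is foliated by minimal geodesics in every direction and has positive entropy. The same construction gives smoothly integrable metrics on $T^2$ which are not Liouville. We also determine the optimal modulus of continuity of the asymptotic direction in the case of zero entropy.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a $C^\infty$ Riemannian metric on $T^2=\Br^2/\Bz^2$, and let $h_{top}(g)$ be the topological entropy of its geodesic flow on $ST^2$. For $v\in ST^2$ let $\gamma_v:\Br\to\Br^2$ be a lift of the geodesic with initial vector $v$. Its \emph{asymptotic direction} is $\delta(v)=\lim_{t\to\infty}\gamma_v(t)/\|\gamma_v(t)\|$, if this limit exists. The slope of $\delta(v)$ is the \emph{rotation number}. A geodesic in $\Br^2$ is \emph{minimal} if it minimizes length between any two of its points.

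\begin{dfn}
We call $g$ \emph{ordered at large scale} if the following hold.
\begin{enumerate}
\item[(A)] Every $\gamma_v$ is injective, escapes to infinity and lies between two parallel lines. Moreover $\delta(v)$ exists and $\delta(-v)=-\delta(v)$.
\item[(B)] The map $\delta:ST^2\to S^1$ is continuous and surjective.
\item[(C)] If $\gamma_v$ crosses its translate by $z\in\Bz^2$ infinitely often, then $z$ is parallel to $\delta(v)$.
\item[(D)] For each rotation number there is a foliation of $\Br^2$ by minimal geodesics with this rotation number. All geodesics with irrational rotation number are minimal.
\end{enumerate}
\end{dfn}

Glasmachers and Knieper proved that $h_{top}(g)=0$ implies (A)--(C) in \cite[Theorems I--III]{GK1}, and that it implies (D) in \cite{GK2}. The natural strengthening would be that zero entropy implies integrability in the sense of Liouville and Arnold. This is the third of the open problems which close \cite{GK2}. Our first theorem disproves it.\\

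\noindent{\bf Theorem~I.}
{\it Every $C^\infty$-neighborhood of the Euclidean metric on $T^2$ contains a Riemannian metric $g$ with $h_{top}(g)=0$ whose geodesic flow is ergodic, for the Liouville measure, on a non-empty open invariant subset of $ST^2$. In particular, every continuous constant of motion is constant on this set, and the flow is not integrable.}\\

The first problem in \cite{GK2} asks whether the foliations in (D) force zero entropy. They do not, even together with (A)--(C).\\

\noindent{\bf Theorem~II.}
{\it Every $C^\infty$-neighborhood of the Euclidean metric on $T^2$ contains a Riemannian metric $g$ which is ordered at large scale and has $h_{top}(g)>0$.}\\

A metric on $T^2$ is \emph{Liouville} if its lift has the form $(f_1(u)+f_2(v))(du^2+dv^2)$, in coordinates in which the deck transformations are translations preserving $f_1$ and $f_2$. The fourth problem in \cite{GK2}, attributed there to Kozlov, Fomenko, Sinai and others, asks whether there are other integrable metrics. For smooth integrals there are.\\

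\noindent{\bf Theorem~III.}
{\it Every $C^\infty$-neighborhood of the Euclidean metric on $T^2$ contains a Riemannian metric which is not Liouville and has a smooth Morse--Bott constant of motion on $ST^2$, whose critical set consists of finitely many closed orbits.}\\

What does survive of integrability is the constant of motion $\delta$. The following quantitative form of \cite[Theorem II]{GK1} is a short consequence of \cite{GK1,GK2}.\\

\noindent{\bf Theorem~IV.}
{\it If $h_{top}(g)=0$, there is a constant $C$ such that
$$\|\delta(v)-\delta(w)\|\le \frac{C}{|\log\dist(v,w)|}\qquad\text{whenever }0<\dist(v,w)\le\tfrac12 .$$
For some metrics of zero entropy this order of magnitude is attained.}

\begin{remo}~
\begin{enumerate}
\item[1)] The closest earlier result is due to Schr\"oder \cite{S}, who constructed reversible \emph{Finsler} metrics on $T^2$ with zero entropy and an open ergodic component. As he does, we start from a torus of revolution containing a round band. A Finsler metric can be changed in a part of the phase space only. A change of a Riemannian metric affects all geodesics through its support, and it must not break any of the rational invariant tori. This is the difficulty we have to overcome. By \cite{S}, the ergodic set in Theorem~I cannot be a whole component of the set of non-minimal vectors.
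\item[2)] Clarke \cite{Cl} and Liu, Liu, Ures and Zhang \cite{LLUZ} recently obtained positive Liouville entropy near the round sphere by realizing prescribed return maps. Clarke's theorem prescribes the return map on a disc in a section. Our problem requires control of all orbits, and we do not use these papers.
\item[3)] Corsi and Kaloshin \cite{CK} found a non-Liouville metric on $T^2$ which is integrable on an open part of $ST^2$. Henheik \cite{He} proved that certain integrable deformations of Liouville metrics remain Liouville. Our metrics are smooth, and we say nothing about analytic metrics or about integrals polynomial in the momenta. We also leave open the second problem of \cite{GK2}, on the number of directions with non-unique foliations.
\item[4)] The idea of recovering a surface from a family of holomorphic discs is due to LeBrun and Mason \cite{LM}. Our charts are local versions of the transport twistor space of Bohr and Paternain \cite{BP1,BP2}. The ergodic map in Theorem~I comes from Berger's analytic version \cite{Be} of the method of Anosov and Katok \cite{AK}. The new ingredient is the Realization Lemma~\ref{real}.
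\end{enumerate}
\end{remo}

The paper is organized as follows. Section two introduces a torus of revolution with three bulges and a class of holomorphic maps. In section three we insert a given map into one bulge and use the other two to cancel its effect on a full turn around the torus. Section four explains how holomorphic discs produce Riemannian metrics. Section five combines these steps in the Realization Lemma. Theorem~I is proved in section six, Theorems~II and III in section seven, and Theorem~IV in the last section.

\section{Tori of revolution and negligible maps}

Fix a smooth odd function $s$ with $s(\frac13-x)=s(x)$, $s(x)=x$ for $|x|\le\frac1{10}$, $s'>0$ on $(-\frac16,\frac16)$ and $s''(\frac16)<0$, which is analytic near $\frac16$. For $N\in\Bn$ put
$$r(x)=\frac1{\cosh(\pi s(x)/N)} .$$
This function has period $\frac13$. Its critical points $x_k=k/6$ are non-degenerate, and $r$ is analytic near them. For even $k$ we have $r(x_k)=1$ and call $x_k$ an \emph{equator}. For odd $k$ we have $r(x_k)=r_0:=\min r$ and call $x_k$ a \emph{neck}. The interval $(x_k,x_{k+1})$ is the \emph{$k$-th slope}.

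A \emph{weight} is a smooth positive $1$-periodic function $a(x)$ which is constant near each $x_k$. It defines the metric
$$g_a=r^2(a^2dx^2+dy^2)=|\omega|^2,\qquad \omega=r(dy-ia\,dx).$$
We write $g_*$ for the metric with $a\equiv1$. As $N\to\infty$, it tends to the Euclidean metric in $C^\infty$. From now on we fix $N$ and two numbers with $r(\frac1{10})<c_-<c_+<1$.

For $\xi\ne0$ in the closed unit disc $\Bd$ put
$$c=\frac r2\Big(\frac1\xi+\xi\Big),\qquad p=\frac r{2i}\Big(\frac1\xi-\xi\Big),\qquad
\eta=c\,dy+ap\,dx=\frac12\Big(\frac\omega\xi+\bar\omega\xi\Big).$$
For $|\xi|=1$ the form $\eta$ runs through the unit covectors of $g_a$, and $c$ is the Clairaut integral. The map $\xi\mapsto c$ takes the open disc onto the sphere $\Bc P^1$ slit along $[-r(x),r(x)]$. We regard $p=p(x,c)$ as the branch of $\sqrt{r(x)^2-c^2}$ on this slit sphere which is positive on the upper side of the slit. It is negative on the lower side, and $c/p=ic/\sqrt{c^2-r^2}$ for real $c>r$. For a base point $x_*$ we have, wherever the integral is regular,
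\begin{equation}\label{theta}
d\eta=dc\wedge d\theta^{x_*},\qquad \theta^{x_*}=y-\int_{x_*}^x\frac{a(x')\,c}{p(x',c)}\,dx' .
\end{equation}

On a slope we can substitute $u=r^2$ in such integrals. If $\psi$ is smooth and vanishes near the lower limit, integration by parts gives, with constants $b_j,b_n'$,
\begin{equation}\label{parts}
\int^U\!\frac{\psi(u)\,du}{(u-c^2)^{1/2}}=\sum_{j<n}b_j\psi^{(j)}(U)(U-c^2)^{j+\frac12}+b_n'\!\int^U\!\psi^{(n)}(u)(u-c^2)^{n-\frac12}du .
\end{equation}
The last term is of class $C^{n-1}$ up to either side of the slit. So for $U=r(x)^2$ the integral is a smooth function of $(x,\xi)$ up to $|\xi|=1$.

We now describe the maps that will be realized. Put
\begin{gather*}
\Lambda_b=\{c\in\Bc:\ |\im c|<b\min(\re c-c_-,\,c_+-\re c)\},\\
\cU(b,R)=\Lambda_b\times\{\theta\in\Bc/\Bz:\ |\im\theta|<R\}.
\end{gather*}
Let $d(c)$ be the distance from $c$ to the two vertices $c_\pm$ of the rhombus $\Lambda_b$. \emph{Symplectic} refers to $dc\wedge d\theta$, and $[f]$ denotes the translation $(c,\theta)\mapsto(c,\theta+f(c))$. For a function or a map put $F^*(z)=\overline{F(\bar z)}$, and call $F$ \emph{real} if $F^*=F$.

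To avoid bookkeeping of constants we work with sequences. Our objects depend on a suppressed index $\nu\to\infty$, and all statements are made for large $\nu$.

\begin{dfn}
A sequence of holomorphic functions on $\Lambda_b$ is \emph{regular} if the functions and all their derivatives are bounded and converge uniformly. A sequence of holomorphic functions $f$ on $\cU(b,R)$ is \emph{negligible} if $\sup|f|/d(c)^n\to0$ for every $n\ge 0$. A \emph{negligible map} is a sequence of holomorphic symplectic maps $\id+(f_1,f_2)$ with negligible $f_1,f_2$.
\end{dfn}

We allow ourselves, finitely many times, to decrease $b$ and to decrease $R$ by an amount depending only on $N$ and $c_\pm$. Cauchy's estimates on discs of radius comparable to $d(c)$ then show that derivatives of negligible functions are negligible. They also show that negligible maps are closed under composition, inversion, and conjugation by regular translations.

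A negligible map $G$ is exact. Indeed, the period of the closed form $G^*(c\,d\theta)-c\,d\theta$ over a circle $c=\mathrm{const}$ is constant and tends to zero at a vertex. A real negligible map restricts to a diffeomorphism of the annulus
$$\mathbb A=[c_-,c_+]\times\Br/\Bz$$
which agrees with the identity to infinite order on $\partial\mathbb A$. An example of a function vanishing to infinite order at the vertices of every $\Lambda_b$ is
$$w(c)=\exp\Big(-\frac1{c-c_-}-\frac1{c_+-c}\Big).$$

For $c\in[c_-,c_+]$ define, with integrals over the $k$-th slope,
$$\tau_k(c)=\int_{r>c}\frac{ac\,dx}{\sqrt{r^2-c^2}},\qquad \ell_k(c)=\int_{r<c}\frac{ac\,dx}{\sqrt{c^2-r^2}},$$
and put
$$t_k^\pm=\pm(\tau_{k-1}+\tau_k)\quad(k\text{ even}),\qquad t_k^\pm=i(\ell_{k-1}+\ell_k)\quad(k\text{ odd}).$$
The metric $g_*$ is round for $|x|\le\frac1{10}$, and the substitution $u=\sinh(\pi x/N)$ shows that $\tau_k\equiv N/2$ for $a\equiv1$.

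\begin{lemma}\label{reflect}
Let $a\to1$ in $C^\infty$. If one of $\tau_k,\ell_k$ extends to a regular function on $\Lambda_b$, then so does the other.
\end{lemma}

\begin{proof}
The integral of $ac/p$ over the slope is holomorphic for $\im c>0$. By a partition of unity and \eqref{parts}, it is smooth up to the interval $(r_0,1)$ and depends continuously on $a$. Its boundary value is $\tau_k+i\ell_k$. Subtract the known extension and apply the Schwarz reflection principle.
\end{proof}

\section{Cancelling the holonomy}

\begin{lemma}\label{normal}
Let $D^0$ be regular with $\im D^0\ge\varepsilon_0>0$, and let $G$ be a negligible map. Then there are a negligible map $K$ and a negligible function $m(c)$ such that
$$[D^0]\circ G\circ K=K\circ[D^0+m].$$
\end{lemma}

\begin{proof}
Let $R'=R-1$. For $\im D>0$ and a bounded holomorphic function $\varphi=\sum\varphi_ne^{2\pi in\theta}$ on $|\im\theta|<R'$ put
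$$S_D\varphi=\sum_{n\ne0}\frac{\varphi_ne^{2\pi in\theta}}{e^{2\pi inD}-1}.$$
Up to a smoothing operator, $-S_D$ is the projection onto the positive modes. So $S_D$ is bounded in the supremum norm of the strip, and it depends holomorphically on $D$. The function $S_D\varphi$ extends to $-R'<\im\theta<R'+\im D$ and satisfies $S_D\varphi(\theta+D)-S_D\varphi(\theta)=\varphi(\theta)-\varphi_0$.

Write $G=\id+(f_1,f_2)$ and assume $b\le1$. Fix $t\in\Lambda_{b/2}$, and let $\varepsilon(t)$ be the supremum of $|f_1|+|f_2|$ over $|c-t|\le b\,d(t)/4$. We look for a curve $K_t(\theta)=(t+u(\theta),\theta+v(\theta))$ and a number $D=D^0(t)+m$. Given $(u,v,m)$, put
\begin{gather*}
\tilde u=S_D(f_1\circ K_t),\qquad \varphi=f_2\circ K_t+D^0(t+\tilde u+f_1\circ K_t)-D^0(t),\\
\tilde v=S_D\varphi,\qquad \tilde m=\varphi_0 .
\end{gather*}
For a suitable constant $C$, the map $(u,v,m)\mapsto(\tilde u,\tilde v,\tilde m)$ preserves the ball of radius $C\varepsilon(t)$. Its Lipschitz constant there is $O(\varepsilon(t)/d(t))$, which tends to zero uniformly in $t$. So it has a fixed point, which is holomorphic in $t$ and negligible. The fixed point satisfies
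$$[D^0]\circ G\circ K_t(\theta)=K_t(\theta+D)+(\mu,0),$$
where $\mu$ is the mean value of $f_1\circ K_t$. Integrate $c\,d\theta$ over both sides. Exactness of $[D^0]\circ G$ and Cauchy's theorem give $\mu=0$.

Let $K(t,\theta)=K_t(\theta)$ and $K^*(dc\wedge d\theta)=j\,dt\wedge d\theta$. The function $j$ has the periods $1$ and $D$ in $\theta$, so it depends only on $t$. It is therefore the derivative of $t'=\oint_{K_t}c\,d\theta$, and $t'-t$ is negligible. Replacing $t$ by $t'$ makes $K$ symplectic and changes $m$ by a negligible function.
\end{proof}

\begin{prop}\label{chain}
Let $\Phi=[\alpha]\circ G$, where $\alpha\to0$ is a real constant and $G$ is a real negligible map on $\cU(1,R)$, with $R$ large. Then there are a weight $a\to1$, for which all $\tau_k,\ell_k$ are regular, and negligible maps $\Psi_k^\pm=\Psi_{k+6}^\pm$ such that the maps
$$T_k^\pm=\Psi_k^\pm\circ[t_k^\pm]\circ(\Psi_{k-1}^\pm)^{-1}$$
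have the following properties:
\begin{enumerate}
\item[(i)] $T_k^+=T_k^-$ for odd $k$;
\item[(ii)] $T_0^\pm=\Phi^{\pm1}$;
\item[(iii)] $T_2^\pm$ and $T_4^\pm$ are translations by real functions.
\end{enumerate}
\end{prop}

\begin{proof}
We omit the sign $\circ$. Start with the weight $a^0=1+\alpha\beta/N$, where $\beta$ is a fixed periodic cutoff function equal to $1$ on $[-\frac1{10},\frac1{10}]$ and to $0$ on $[\frac18,\frac78]$. For $a^0$ all $\tau_k$ are constant, and $t_0^\pm=\pm(N+\alpha)$. Note that $[N]=\id$. By Lemma~\ref{reflect} the sum $L^0=\ell_0+\dots+\ell_5$ for $a^0$ is regular. It is real, and its real part has a positive lower bound on $\Lambda_b$ for small $b$. Lemma~\ref{normal} gives
$$[iL^0]\Phi=K^+[N+\alpha+m_1+i(L^0+m_2)](K^+)^{-1}$$
with real negligible functions $m_1,m_2$. Apply $F\mapsto F^*$ to this identity, invert it, and conjugate by $\Phi$. With the negligible map $K^-=\Phi(K^+)^*[-\alpha]$ and with $L=L^0+m_2$ we obtain, for both signs,
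\begin{equation}\label{both}
[iL^0]\Phi^{\pm1}=K^\pm[\pm(N+\alpha+m_1)+iL](K^\pm)^{-1}.
\end{equation}

We absorb $m_2$ into the weight. Extend $m_2|_{[c_-,c_+]}$ by zero to a smooth function on $\Br$ and put
$$\psi(\rho)=\frac1\pi\frac d{d\rho}\int_{0}^\rho\frac{m_2(c)\,dc}{\sqrt{\rho^2-c^2}} .$$
Then $\psi$ is smooth, vanishes for $\rho\le c_-$, and tends to zero in $C^\infty$. By Abel's inversion formula, $\int_0^c\psi(\rho)\,c\,(c^2-\rho^2)^{-1/2}d\rho=m_2(c)/2$. Cut $\psi$ off between $c_+$ and $1$, and define $a$ by adding $\psi(r)|r'|$ to $a^0$ on the slopes with $k\equiv2,4 \pmod 6$. This increases $\ell_2$ and $\ell_4$ by $m_2/2$. By Lemma~\ref{reflect} all $\tau_k,\ell_k$ remain regular. For the weight $a$ we have
$$t_0^\pm=\pm(N+\alpha),\qquad t_2^\pm=t_4^\pm=\pm\tau,\qquad t_k^\pm=iL_k\quad(k=1,3,5),$$
with real regular functions $\tau,L_k$ and $L_1+L_3+L_5=L$.

Put $\vartheta=\tau-m_1/2$ and define
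\begin{align*}
T_0^\pm&=\Phi^{\pm1},& T_1^\pm&=[-iL_3-iL_5](K^+)^{-1}[iL^0],\\
T_2^\pm=T_4^\pm&=[\pm\vartheta],& T_3^\pm&=[-\vartheta-iL_5](K^-)^{-1}K^+[\vartheta+iL_3+iL_5],\\
&& T_5^\pm&=K^-[iL_5].
\end{align*}
These maps satisfy (i)--(iii), and each $T_k^\pm$ is the composition of $[t_k^\pm]$ with a negligible map. Multiplying out gives
$$T_5^\pm T_4^\pm T_3^\pm T_2^\pm T_1^\pm=K^\pm[\pm2\vartheta](K^\pm)^{-1}[iL^0].$$
Together with \eqref{both} this yields
$$T_5^\pm\cdots T_0^\pm=K^\pm[t_0^\pm+\dots+t_5^\pm](K^\pm)^{-1}.$$
Now set $\Psi_{-1}^\pm=K^\pm$ and $\Psi_k^\pm=T_k^\pm\Psi_{k-1}^\pm[-t_k^\pm]$ for $0\le k\le5$. These maps are negligible, and the last identity says that $\Psi_5^\pm=\Psi_{-1}^\pm$. Extend periodically.
\end{proof}

\section{Holomorphic discs}

\begin{dfn}
A \emph{chart} for $g_a$ over an open set $V\subset\Br\times\Br/\Bz$ consists of:
\begin{itemize}
\item a complex surface $W$ with a meromorphic $2$-form $\Omega$ which has no zeros and a double pole along a smooth curve $Q$;
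\item a holomorphic involution $\iota$ with fixed set $Q$ and $\iota^*\Omega=-\Omega$;
\item an $\iota$-invariant real surface $P\subset W\setminus Q$ on which $\Omega$ is real and non-degenerate, so that $P$ is totally real;
\item a smooth map $\Pi:V\times\Bd\to W$, holomorphic in $\xi$, with
$$\Pi^*\Omega=d\eta,\qquad \Pi(q,-\xi)=\iota\Pi(q,\xi),\qquad \Pi(V\times S^1)\subset P,$$
such that each disc $\Pi(q,\cdot)$ meets $Q$ only at $\xi=0$, and transversally.
\end{itemize}
\end{dfn}

The discs are immersed, because $d\eta(\partial_\xi,\cdot)\ne0$. We use two kinds of charts. In both, $c$ is a meromorphic function on $W$ which is real on $P$. We freely shrink $W$ to a neighborhood of the discs.

\smallskip
\noindent{\it Slope charts.} Let $V$ be a strip whose closure lies over the $k$-th slope, and let $x_n$ be the neck at which this slope ends. Choose a cutoff function $\chi$ on the slope which vanishes near $x_n$. We require that the support of $1-\chi$ lies between $x_n$ and $\overline V$, is disjoint from $\overline V$, and lies in $\{r<c_-\}$. Put
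$$\theta=y-\int_{x_n}^x\chi\,\frac{ac}p\,dx',\qquad \Pi=(c,\theta),\qquad W=\Bc P^1\times\Bc/\Bz,$$
with $\Omega=dc\wedge d\theta$, $Q=\{c=\infty\}$ and $\iota(c,\theta)=(-c,\theta)$. The map $\Pi$ is smooth by \eqref{parts}. For $|\xi|=1$ the number $\im\theta$ is an Abel integral over $\{r<|c|\}$. It is a smooth even function of $c\in(-1,1)$ alone, and the graph of this function defines $P$.

\smallskip
\noindent{\it Critical charts.} Let $q_0$ be a point with $x=x_k$. Near $q_0$ the weight is constant and $r$ is analytic. Treat $z=y-iax$ and $z'=y+iax$ as independent complex variables. Then $\eta=\frac r2(dz/\xi+\xi\,dz')$, and the kernel of $d\eta$ is spanned by the holomorphic vector field
$$Y=\partial_{z'}+\xi^2\partial_z+\xi\,r^{-1}(r_{z'}-\xi^2r_z)\,\partial_\xi .$$
Let $W$ be a thin neighborhood of $\{q_0\}\times\Bd$ in the transversal $\{z'=z'(q_0)\}$. For a small neighborhood $V$ of $q_0$, let $\Pi$ be the projection along $Y$. Put $\Omega=d\eta|_W$, $Q=\{\xi=0\}$ and $\iota(z,\xi)=(z,-\xi)$. On the real set $V\times S^1$ the map $\Pi$ has rank two, it is constant along geodesics, and it embeds the circle over $q_0$. So its image near that circle is a surface $P$ with the required properties. If $q\in V$ has $x$-coordinate $x_*$, then $c$ and $\theta^{x_*}$ are first integrals of $Y$. By \eqref{theta} they are holomorphic coordinates on $W$ along $\Pi(q,\Bd\setminus\{\pm1\})$, with $1/c$ in place of $c$ near $Q$. In these coordinates $P$ is the real locus.

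\smallskip
\noindent{\it Turning coordinates.} A chart \emph{has index $k$} if it is a slope chart on the $k$-th slope, or a critical chart at $x_k$ or $x_{k+1}$. Suppose all $\tau_k,\ell_k$ are regular. Over $c\in\Lambda_b$ put
$$\theta_k=\theta^{x_n}\pm i\ell_k(c),$$
where $x_n$ is the neck of the $k$-th slope, and the sign is $+$ if $x_n$ is its left end. For a real geodesic, $\theta_k$ is the $y$-coordinate of its turning point on this slope.

In a slope chart, $\theta_k-\theta$ is a regular function of $c$. In a chart at a neck, so is $\theta_k-\theta^{x_n}$. A chart at an equator $x_j$ has two sheets over $\Lambda_b$, one along the closed upper half of $\Lambda_b$ and one along the closed lower half. On each sheet $\theta_k-\theta^{x_j}$ is $\tau_k$ or $-\tau_k$. So in every chart of index $k$ the functions $(c,\theta_k)$ are coordinates over $\Lambda_b$, in which $\Omega=dc\wedge d\theta_k$ and $P$ is contained in the real locus. In a critical chart at $x_k$ we have
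\begin{equation}\label{trans}
\theta_k=\theta_{k-1}+t_k^\pm(c)\qquad\text{for }\pm\im c>0 .
\end{equation}

All these charts depend continuously on the weight. The next lemma is applied to sequences of weights $a\to1$, and convergence is meant in $C^\infty$.

\begin{lemma}\label{discs}
Let a chart over $V$ be given, and let $V'\Subset V$. Let $\Omega'$ be smooth closed complex $2$-forms on $W\setminus Q$ with
$$\Omega'-\Omega\to0,\qquad\Omega'\wedge\Omega'=0,\qquad \iota^*\Omega'=-\Omega',\qquad \Omega'|_P=\Omega|_P,$$
and $\Omega'=\Omega$ on a fixed neighborhood of $Q$. Let $J'$ be the almost complex structure for which $\Omega'$ has type $(2,0)$. Call a $J'$-holomorphic disc $u$ \emph{admissible at $q$} if
$$u(-\xi)=\iota u(\xi),\qquad u(S^1)\subset P,\qquad u(0)=\Pi(q,0).$$
Then there are smooth maps $F:V'\times\Bd\to W$ and functions $\lambda>0$ on $V'$, with $F-\Pi\to0$ and $\lambda\to1$, such that $F(q,\cdot)$ is admissible at $q$ and
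\begin{equation}\label{pull}
F^*\Omega'=d(\lambda\eta).
\end{equation}
Every disc which is admissible at $q$ and lies in a fixed $C^2$-neighborhood of $\Pi(q,\cdot)$ equals $F(q,\cdot)$ up to a rotation of $\xi$.
\end{lemma}

\begin{proof}
We apply the implicit function theorem in the H\"older class $C^{1,1/2}$ at $u=\Pi(q,\cdot)$, for $a\equiv1$ and $\Omega'=\Omega$. The linearized operator is $\bar\partial$ on the equivariant sections $n$ of $u^*TW$ with $n(S^1)\subset TP$ and $n(0)=0$. We treat the tangent bundle and the normal bundle of $u$ separately. In both cases we meet the scalar Riemann--Hilbert problem with Maslov index two, which is surjective; see \cite[Appendix C]{MS}. Surjectivity passes to the even and to the odd functions.

A tangential section is $v\,\partial_\xi$, with $v$ odd and $v/\xi$ imaginary on $S^1$. The kernel is $\Br\,i\xi\partial_\xi$, which corresponds to rotations. The normal bundle is trivialized by $n\mapsto\psi=\xi^2\Omega(\partial_\xi u,n)$. Here $\psi$ is even and $\psi/\xi$ is imaginary on $S^1$. The holomorphic solutions are $\zeta-\bar\zeta\xi^2$ with $\zeta\in\Bc$. Hence the normal operator is bijective once we impose $\psi(0)=0$, which is the condition $n(0)=0$.

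So the linearization is surjective, and its kernel consists of the infinitesimal rotations. The implicit function theorem and elliptic regularity give a smooth family $F$ of admissible discs with $F-\Pi\to0$, together with the uniqueness statement.

Since $\Omega'$ has type $(2,0)$, we can write $F^*\Omega'=d\xi\wedge\gamma+\gamma'$, where $\gamma$ and $\gamma'$ are forms on $V'$ depending on $\xi$. As $F^*\Omega'$ is closed, $\gamma$ is holomorphic in $\xi\ne0$. It has a pole of order at most two at $0$. It is even in $\xi$ by equivariance. The form $i\xi\gamma$ is real on $S^1$ because $\Omega'|_P$ is real. By reflection, $\xi\gamma=\frac12(-\omega'/\xi+\bar\omega'\xi)$ for a complex $1$-form $\omega'$ on $V'$. The form
$$F^*\Omega'-\tfrac12\,d(\omega'/\xi+\bar\omega'\xi)$$
is closed and contains neither $d\xi$ nor $d\bar\xi$, so it does not depend on $\xi$. It is also odd in $\xi$, so it vanishes.

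Finally, take coordinates $(z_1,z_2)$ with $Q=\{z_2=0\}$. The coefficient of $\xi^{-2}$ in $\gamma$ is a multiple of the differential of $q\mapsto z_1(F(q,0))=z_1(\Pi(q,0))$. The same holds for $\Pi$ in place of $F$. Therefore $\omega'=\lambda\omega$ for a complex function $\lambda\to1$. We rotate each disc so that $\lambda>0$.
\end{proof}

The forms $\lambda\eta$ identify $V'\times S^1$ with the unit cotangent bundle of the Riemannian metric $\lambda^2g_a$. By \eqref{pull}, the map $F:V'\times S^1\to P$ pulls $\Omega|_P$ back to the canonical $2$-form. Hence \emph{it is a submersion which is constant along the geodesic flow of $\lambda^2g_a$}. We use the coordinate $\xi$ to identify the unit tangent bundles of all our metrics with $T^2\times S^1$.

\section{Central geometric argument}

\begin{lemma}[Realization Lemma]\label{real}
There is $R>0$, depending only on $N$ and $c_\pm$, with the following property. Let $\Phi=[\alpha]\circ G$, where $\alpha\to0$ is real and $G$ is a real negligible map on $\cU(1,R)$. Then there are Riemannian metrics $g\to g_*$ on $T^2$ and smooth odd functions $I\to c$ on $ST^2$, both converging in $C^\infty$, such that:
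\begin{enumerate}
\item[(a)] The component $A$ of $I^{-1}[c_-,c_+]$ which meets $\{x=0\}$ is invariant under the geodesic flow. It has a global cross-section which is symplectomorphic to $\mathbb A$ and has return map $\Phi^2$.
\item[(b)] The function $I$ is a constant of motion outside $A\cup(-A)$. Its critical set consists of twelve closed orbits, close to those of $c$, and its critical values are $\pm1$ and $\pm r_0$.
\item[(c)] Let $B\in C^\infty(\mathbb A)$ be $\Phi$-invariant, with $B-c$ vanishing to infinite order on $\partial\mathbb A$. Then the invariant extension of $B$ to $A$ fits smoothly with $I$ along $\partial A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a$ and $\Psi_k^\pm$ from Proposition~\ref{chain}. Cover $\Br\times\Br/\Bz$ by a $1$-periodic, locally finite family of sets $V'\Subset V$ carrying charts for $g_a$. We choose the critical charts so small that $r\notin[c_-,c_+]$ on their domains. The coordinate $\im\theta_k$ is bounded on the discs by a constant depending only on $N$ and $c_\pm$. So if $R$ is large, all maps below are defined near the discs.

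\smallskip
\noindent{\it Step 1: the deformed forms.} Choose a smooth function $\varphi(c)$ on $\Lambda_b$ which equals $1$ on $\Lambda_{b/3}$ and $0$ outside $\Lambda_{2b/3}$, and whose derivatives are bounded by powers of $1/d(c)$. In the coordinates $(c,\theta_k)$ put
$$\sigma_k^\pm=\id+\varphi(c)\big((\Psi_k^\pm)^{-1}-\id\big).$$
These are diffeomorphisms which tend to the identity in $C^\infty$ and agree with it to infinite order at $c=c_\pm$. In a chart of index $k$ define
$$\Omega_k=(\sigma_k^\pm)^*\Omega\qquad\text{over }\Lambda_b\cap\{\pm\im c>0\}.$$
At an equator this is done on the corresponding sheet only. Over $-\Lambda_b$ define $\Omega_k$ by $\iota^*\Omega_k=-\Omega_k$, and elsewhere put $\Omega_k=\Omega$.

Since $\Psi_k^\pm$ is symplectic, $\Omega_k=\Omega$ over $\Lambda_{b/3}$. The same holds outside $\pm\Lambda_{2b/3}$, and $\Omega_k-\Omega$ vanishes to infinite order at the vertices. So $\Omega_k$ is smooth and satisfies all hypotheses of Lemma~\ref{discs}. For each chart of index $k$ we obtain a family of discs $F_k$ and a function $\lambda_k$.

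\smallskip
\noindent{\it Step 2: the functions $\lambda_k$ fit together.} We compare two charts, or the two indices of one critical chart, near a point $q$. It suffices to find a transition map which preserves the deformed forms and $P$, commutes with $\iota$, fixes the points $\Pi(\cdot,0)$, and moves $\Pi(q,\cdot)$ only slightly. Such a map sends admissible discs to admissible discs. By the uniqueness in Lemma~\ref{discs} it matches the two families up to rotations. By \eqref{pull} the rotations are trivial and the two functions $\lambda$ agree.

Near a boundary point $\xi\ne\pm1$ the transition map is needed on one side only. Indeed, $c\circ\Pi(q,\cdot)$ is real on $S^1$ and has non-zero derivative there. Hence near such a point every $C^1$-close disc with boundary in $P$ stays on the same side of $\{\im c=0\}$ as $\Pi(q,\cdot)$. It is enough that the transition map is defined on this side and is smooth up to $\im c=0$.

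First consider two charts with the same index $k$. Two slope charts can be taken with the same $\chi$, and then they coincide. Two critical charts are identified by the flow of $Y$. Now take a slope chart and a critical chart, and let $x_*$ be the $x$-coordinate of $q$. Away from $\xi=\pm1$ we use
$$\theta=\theta^{x_*}-\int_{x_n}^{x_*}\chi\,\frac{ac}p\,dx' .$$
The integral is a holomorphic function of $c$ on the slit sphere, smooth up to either side of the slit. Near $\xi=\pm1$ the function $\theta$ is analytic in $(x,y,\xi)$, as one sees by taking $p$ as the variable of integration near the upper limit. It is a first integral of $Y$, so $(c,\theta)$ defines a local biholomorphism from the critical chart to the slope chart. The two descriptions agree where both apply. In all three cases the transition map intertwines the maps $\Pi$ and preserves $P$, $\Omega$, $c$ and $\theta_k$. Hence it preserves $\Omega_k$.

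Next consider the indices $k-1$ and $k$ in a critical chart at $x_k$. Over $\Lambda_b\cap\{\pm\im c\ge0\}$ define
$$H=(\sigma_k^\pm)^{-1}\circ[t_k^\pm]\circ\sigma_{k-1}^\pm,$$
as a map from the coordinates $(c,\theta_{k-1})$ to the coordinates $(c,\theta_k)$. By \eqref{trans}, $H$ is the identity of $W$ outside $\Lambda_{2b/3}$. Extend it equivariantly over $-\Lambda_b$ and by the identity elsewhere. Then $H\to\id$ in $C^\infty$ and $H^*\Omega_k=\Omega_{k-1}$. Near the interval $(c_-,c_+)$ we have $H=T_k^\pm$.

At a neck this interval lies in the interior of the discs. The two definitions of $H$ fit together along it by Proposition~\ref{chain}(i), and $H$ is the identity near $P$. At an equator the two definitions live on different sheets, and $H$ preserves $P$ because $T_k^\pm$ is real. In both cases $H$ is a transition map as required. Thus
\begin{equation}\label{glue}
\lambda_k=\lambda_{k-1},\qquad F_k=H\circ F_{k-1}\qquad\text{near }x=x_k .
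\end{equation}
All data are periodic under $x\mapsto x+1$, $k\mapsto k+6$. So the $\lambda_k$ define a function $\lambda\to1$ on $T^2$, and we put $g=\lambda^2g_a$.

\smallskip
\noindent{\it Step 3: the geodesic flow of $g$.} Over a neighborhood of the closed $k$-th slope, $I_k=c\circ F_k$ is a well-defined odd constant of motion on unit vectors, and $I_k\to c$. By \eqref{glue} and Proposition~\ref{chain} we have $I_k=I_{k-1}$ near $x_k$, except when $k\equiv0\pmod 6$ and both $|I_k|$ and $|I_{k-1}|$ lie in $(c_-,c_+)$. Patch $I_{-1}$ and $I_0$ by a partition of unity in $x$ near $x=0$. This defines $I$. The set $A$ is invariant, and $I$ is a constant of motion outside $\pm A$.

Critical points of $I$ can occur only near those of $c$, which form the twelve circles $\{x=x_k,\ \xi=\pm1\}$. There $I=c\circ F_k$ with a submersion $F_k$. In a critical chart at $x_k$ the function $c|_P$ has exactly two critical points, with the values $\pm r(x_k)$. Their preimages under $F_k$ are pieces of orbits. This proves (b).

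The tube $A$ and the flow on it are $C^\infty$-close to those of $g_*$. So every orbit in $A$ crosses the annuli $\Sigma^\pm=A\cap\{x=0,\ \pm p>0\}$ alternately and transversally. In turning coordinates $F_{-1}$ and $F_0$ map $\Sigma^\pm$ symplectomorphically onto $\mathbb A$, and by \eqref{glue}
$$F_0=\Phi^{\pm1}\circ F_{-1}\qquad\text{on }\Sigma^\pm .$$
The map $F_0$ is constant along an orbit from $\Sigma^+$ to $\Sigma^-$, and $F_{-1}$ is constant along an orbit from $\Sigma^-$ to $\Sigma^+$. Hence, in the coordinates $F_0$, the return map to $\Sigma^+$ is $\Phi^2$. This proves (a).

In (c) the invariant extension is $B\circ F_0$ for $x\ge0$ and $B\circ F_{-1}$ for $x\le0$. It agrees with $I$ to infinite order on $\partial A$.
\end{proof}

\begin{prop}\label{large}
The metrics $g$ of the Realization Lemma are ordered at large scale. Moreover, $h_{top}(g)>0$ if and only if $\Phi|_{\mathbb A}$ has positive topological entropy.
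\end{prop}

\begin{proof}
Since $I$ is $C^2$-close to $c$, on each fiber of $ST^2$ it has one non-degenerate maximum, one non-degenerate minimum, and no other critical point. The fiberwise maximum is a smooth function on $T^2$. Its least value is a critical value of $I$ close to $r_0$, so it equals $r_0$.

Hence for $|t|<r_0$ the set $\{I=t\}$ consists of two smooth invariant graphs over $T^2$. An invariant surface in $ST^2$ is Lagrangian, so each graph is a closed $1$-form of norm one. It calibrates its geodesics, which are therefore minimal and foliate $\Br^2$. As $t\to\pm r_0$, these graphs converge uniformly to continuous invariant graphs, which again give foliations by minimal geodesics. So all vectors with $|I|\le r_0$ are minimal. Minimal geodesics satisfy (A), cross each translate at most once, and have a direction depending continuously on the initial vector \cite{Hed,Ba}.

The three critical orbits with $I=r_0$ are closed geodesics near the necks. Over such a geodesic the fiberwise maximum of $I$ is $r_0$, and it is attained only at the tangent vector. So every other geodesic with $I\ge r_0$ stays strictly between two consecutive lifts of these closed geodesics. Also $\dot y$ has a positive lower bound on $\{I\ge r_0\}$, because $I$ is close to $c$. Thus these geodesics are graphs over the $y$-axis with $\delta=(0,1)$, and they are disjoint from their translates by non-vertical vectors. The case $I\le-r_0$ is symmetric.

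This proves (A), (C) and the continuity of $\delta$. A continuous odd map from a fiber to $S^1$ is surjective, so (B) holds. The leaves of each of the above foliations are disjoint, so they have the same rotation number. This gives (D).

Now let $\mu$ be an ergodic invariant measure carried by the complement of $\pm A$. Either $\mu$ lives on a closed orbit, or $dI$ is an invariant covector field which is non-zero $\mu$-almost everywhere. In the second case the flow direction and $dI$ give two zero Lyapunov exponents, and the third is zero because the flow preserves volume. By Ruelle's inequality $\mu$ has zero entropy. On $A$ the flow is a suspension of $\Phi^2$, and on $-A$ it is the reversed flow. The variational principle completes the proof.
\end{proof}

\section{Zero entropy without integrability}

After an affine change of the variable $c$, which only rescales $dc\wedge d\theta$, we may assume in this section that $c_\pm=\pm2$. Put
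$$\cK_\rho=\{1\le|\re c|\le\rho,\ |\im c|\le\rho,\ |\im\theta|\le\rho\}.$$
We use two results from \cite[\S1.3 and \S2.2]{Be}. The first goes back to \cite{AK}.

\begin{theorem}[Berger]\label{berger}
Let $q\in\Bn$.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there is a smooth Hamiltonian diffeomorphism $k_0$ of $\Br\times\Br/\Bz$, generated by Hamiltonians with compact support in $\{|c|<1\}$, which commutes with $[1/q]$ and has the following property. It sends the Lebesgue measure of every circle $c=\mathrm{const}$ with $|c|\le1-\varepsilon$ to a measure which is $\varepsilon$-close, in the Wasserstein metric, to the normalized area of $\{|c|\le1\}$.
\item[(b)] Let $k_0$ commute with $[1/q]$ and be generated by Hamiltonians supported in $\{|c|\le1-\varepsilon'\}$, and let $\rho>1$. Then there is a real Hamiltonian diffeomorphism $k$ which extends to a holomorphic automorphism of $\Bc\times\Bc/\Bz$, commutes with $[1/q]$, satisfies $|k-\id|<1/\rho$ on $\cK_\rho$, and is as close as we wish to $k_0$ on the real set $\{|c|\le1-\varepsilon'\}$.
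\end{enumerate}
\end{theorem}

\begin{prop}\label{ergodic}
For every $R$ there are real numbers $\alpha\to0$ and a real negligible map $G$ on $\cU(1,R)$ such that $\Phi=[\alpha]\circ G$ has zero topological entropy on $\mathbb A$, and $\Phi^2$ is ergodic on a non-empty open invariant subset of $\mathbb A$.
\end{prop}

\begin{proof}
Fix $\rho=R+10$ and a small $\varepsilon>0$. We first repeat Berger's induction, in order to keep the result close to the identity and to treat its square. Let $(\varphi_j)$ be a dense sequence of compactly supported continuous functions on the real cylinder. Start with $h_1=\id$ and $\alpha_1=0$.

Suppose that $h_n$ and a rational $\alpha_n$ with denominator $q_n$ are given, and put $f_n=h_n[\alpha_n]h_n^{-1}$. By Theorem~\ref{berger} we can choose $k$, commuting with $[1/q_n]$, such that $h_{n+1}=h_nk$ has two properties. It is as close as we wish to $h_n$ on $\cK_\rho$. For $j\le n$, the means of $\varphi_j\circ h_{n+1}$ over the circles with $|c|\le1-1/n$ are within $1/n$ of a common constant. Note that $h_{n+1}[\alpha_n]h_{n+1}^{-1}=f_n$.

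Choose $\alpha_{n+1}$ very close to $\alpha_n$, with a large odd denominator $q_{n+1}$. Then $f_{n+1}$ is as close as we wish to $f_n$ on $\{|c|,|\im\theta|\le\rho+n\}$. Moreover, the averages of $\varphi_1,\dots,\varphi_n$ over $q_{n+1}$ iterates of $f_{n+1}^2$ are within $2/n$ of constants on $h_{n+1}\{|c|\le1-1/n\}$. We make all later changes so small that this remains true, with $3/n$, for $f=\lim f_n$.

If the changes are small enough, we obtain limits $\alpha=\lim\alpha_n$ and $h=\lim h_n|_{\cK_\rho}$ with $fh=h[\alpha]$ and
$$|\alpha|<\varepsilon,\qquad |h-\id|<\varepsilon\ \text{ on }\cK_\rho,\qquad |f-\id|<\varepsilon\ \text{ on }\{|c|,|\im\theta|\le\rho\}.$$
By Cauchy's estimates in $\theta$, the real curves $h_n\{c=\pm1\}$ converge in $C^1$. Their limits bound an open $f$-invariant annulus $O$. Along the times $q_{n+1}$, the Birkhoff averages of each $\varphi_j$ under $f^2$ approach constants in $L^1(O)$. So $f^2$ is ergodic on $O$.

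On the compact invariant annulus between the real curves $h\{c=\pm2\}$, the map $f$ has zero entropy. Otherwise it would have a hyperbolic periodic point by Katok's theorem \cite{K80}. This point would persist for the maps $f_n$, which have finite order.

It remains to conjugate $f$ to a map which agrees with $[\alpha]$ to infinite order at $c=\pm2$. The map $h$ is exact symplectic. So on $\{|c\mp2|<\frac34,\ |\im\theta'|<\rho-1\}$ it has real holomorphic generating functions $S^\pm(c,\theta')=O(\varepsilon)$, periodic in $\theta'$. This means that $h(c,\theta)=(c',\theta')$ is equivalent to
$$c'=c+\partial_{\theta'}S^\pm,\qquad \theta=\theta'+\partial_cS^\pm .$$
Let $\chi^\pm(c)$ be radial cutoff functions which equal $1$ for $|c\mp2|\le\frac14$ and $0$ for $|c\mp2|\ge\frac12$. Put $S^0=\chi^+S^++\chi^-S^-$ and
$$S=S^0-w\cdot\mathcal C\big(w^{-1}\partial_{\bar c}S^0\big),$$
where $\mathcal C$ is the Cauchy--Green operator of $\Lambda_3$, a right inverse of $\partial_{\bar c}$. The support of $\partial_{\bar c}S^0$ avoids the vertices, so $w^{-1}\partial_{\bar c}S^0=O(\varepsilon)$ on $\Lambda_3$. Hence $S$ is real, holomorphic and $O(\varepsilon)$ over $\Lambda_3$, and $S-S^\pm=O(\varepsilon|w|)$ near the vertex $\pm2$.

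So $S$ generates a real symplectic map $\tilde h$ on $\cU(2,R+2)$ which is $O(\varepsilon)$-close to the identity with all derivatives. Near the vertices it agrees with $h$ to infinite order. Now let $\varepsilon\to0$ along a sequence. Since $fh=h[\alpha]$, the difference $f\tilde h-\tilde h[\alpha]$ is negligible. Therefore the equation $\tilde h\Phi=f\tilde h$ defines a map $\Phi=[\alpha]\circ G$ on $\cU(1,R)$, with $G$ real and negligible. Finally, $\tilde h$ maps $\mathbb A$ diffeomorphically onto the annulus between the curves $h\{c=\pm2\}$, which contains $O$.
\end{proof}

\begin{proof}[Proof of Theorem~I]
Choose $N$ so large that $g_*$ lies in the interior of the given neighborhood. Apply the Realization Lemma to the maps of Proposition~\ref{ergodic}. By Proposition~\ref{large} the resulting metrics have zero entropy. The Liouville measure on $A$ is the suspension of the area on $\mathbb A$. So the flow is ergodic on the union of the orbits through the open set of Proposition~\ref{ergodic}, and this union is open.
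\end{proof}

\section{Further examples}

We again choose $N$ large. Let $\exp E$ denote the time-one map of a Hamiltonian $E$, with the sign convention $\exp(\alpha c)=[\alpha]$. Let $E$ be the product of $w(c)$ with a real polynomial in $c$, $\cos2\pi\theta$ and $\sin2\pi\theta$. Then, as $\varepsilon\to0$, both $\exp(\varepsilon E)$ and $[-\varepsilon]\circ\exp(\varepsilon c+\varepsilon E)$ are real negligible maps on $\cU(1,R)$.

\begin{proof}[Proof of Theorem~II]
Let $E=w(c)(2+\cos2\pi\theta)$. On $(c_-,c_+)$ the function $\log w$ is strictly concave, with a non-degenerate maximum at the midpoint $c_0$. So $z_0=(c_0,\frac12)$ is a saddle of $E$, and it has a homoclinic orbit $z(t)$. Fix $\varepsilon>0$, and let $E'$ be another Hamiltonian of the above form. The Melnikov potential of the family $\exp(\varepsilon'E')\circ\exp(\varepsilon E)$ is
$$M(t)=\sum_{n\in\Bz}\big(E'(z(t+n\varepsilon))-E'(z_0)\big).$$
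If $M$ has a non-degenerate critical point, then these maps have a transverse homoclinic point for small $\varepsilon'\neq0$ \cite{DR}.

Such a critical point exists for a suitable smooth function $E'$ with small support near a point of the homoclinic orbit. The function $M\in C^2$ depends continuously on the restriction of $E'$, in the $C^3$-topology, to a neighborhood of the loop. By polynomial approximation of $E'/w$ we can therefore take $E'$ of the required form.

Let $\varepsilon\to0$, and let $\varepsilon'\to0$ fast enough. Then $\Phi=\exp(\varepsilon'E')\circ\exp(\varepsilon E)$ is a real negligible map with positive entropy on $\mathbb A$. The Realization Lemma, with $\alpha=0$, and Proposition~\ref{large} prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~III]
Choose $C>0$ such that $\pm1/C$ are regular values of $w'$ on $(c_-,c_+)$ and are attained. Then $B=c+Cw(c)\cos2\pi\theta$ is a Morse function on $\mathbb A$ with a non-empty set of critical points, all interior. Apply the Realization Lemma to $\Phi=\exp(\alpha B)$, with $0\ne\alpha\to0$. By (b) and (c), the functions $B$ and $I$ define a smooth odd constant of motion whose critical set is a finite union of closed orbits. It is Morse--Bott, because $B$ is Morse and $I$ is $C^2$-close to the Morse--Bott function $c$.

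A critical point of $B$ is a fixed point of $\Phi^2$ without the eigenvalue $1$. Let $\gamma$ be the corresponding closed geodesic. The differential of any smooth constant of motion vanishes along $\dot\gamma$, since it is a covector fixed by the return map. If $g$ were Liouville, we could apply this to the integral
$$\frac{f_2p_u^2-f_1p_v^2}{f_1+f_2}.$$
Its derivative along a fiber of $ST^2$ vanishes only where $p_up_v=0$. So a lift of $\gamma$ would be a coordinate line, and it would not cross any of its translates.

On the other hand, on long bounded intervals this lift is $C^1$-close to a geodesic of $g_*$ with Clairaut value in $[c_-,c_+]$. Such a geodesic has the form $\sinh(\pi x/N)=C'\sin(\pi(y-y_0)/N)$, with $C'$ bounded away from zero. It crosses its translate by $(0,1)$ transversally, and hence so does the lift of $\gamma$. This is a contradiction.
\end{proof}

\section{Regularity of the asymptotic direction}

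\begin{proof}[Proof of Theorem~IV]
By \cite{GK2}, every geodesic is minimal or lies between two neighboring lifts of closed minimal geodesics. Minimal geodesics stay within a uniform distance of straight lines \cite{Hed}. The strip between two neighboring lifts contains no translate of its boundary in its interior, so its width is uniformly bounded. Hence there is $D$ such that $\gamma_v(t)-\gamma_v(0)$ is within distance $D$ of the line $\Br\,\delta(v)$ for all $v$ and $t$.

The function $\Delta(v,t)=\langle\gamma_v(t)-\gamma_v(0),\delta(v)\rangle$ is a continuous additive cocycle, and it tends to $+\infty$ as $t\to\infty$ for every $v$. By compactness there is $T$ such that each $v$ has a time $t\in[0,T]$ with $\Delta(v,t)\ge1$. So for each $n$ there is $t\in[0,nT]$ with $\Delta(v,t)\ge n$.

By Gronwall's inequality there is $C_1$ such that, if $\dist(v,w)\le e^{-C_1n}$, suitable lifts $\gamma_v$ and $\gamma_w$ stay at Euclidean distance at most $1$ on $[0,nT]$. The vector $\gamma_v(t)-\gamma_v(0)$ then has length at least $n$ and lies within $D+2$ of both lines $\Br\,\delta(v)$ and $\Br\,\delta(w)$. So $\delta(w)$ is within $O(1/n)$ of $\pm\delta(v)$. For large $n$ the sign is $+$, by the uniform continuity of $\delta$. This proves the estimate.

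For sharpness take the torus of revolution $g_*$, which has zero entropy. A vector at $x=0$ with $p>0$ and Clairaut value $c<r_0$ has rotation number $\int_0^1c\,(r^2-c^2)^{-1/2}dx$. The minima of $r$ are non-degenerate, so this integral is comparable to $|\log(r_0-c)|$ as $c\uparrow r_0$. The limiting vector has direction $(0,1)$ and lies at a distance comparable to $r_0-c$.
\end{proof}

\end{document}
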